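\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{varrem}[Thm]{}
\theoremstyle{remark}
\newtheorem{Rems}[Thm]{Remarks}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\Cal}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert#1\rVert}

\begin{document}
\title{A Growth Gap for Locally Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22D05; Secondary 20F65, 20F69, 20D06, 60B15}

\begin{abstract}
We show that a compactly generated locally compact group has polynomial growth
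as soon as $\lambda(V^n)\le n^{c\log n}$ for infinitely many $n$, where $c>0$
is an absolute constant. For discrete and for totally disconnected groups one
value of $n$ suffices. This extends Losert's theorem on near polynomial growth
and improves the bound $n^{c(\log\log n)^c}$ of Shalom and Tao for discrete
groups. As an application, every non-abelian finite simple group $G$ has
diameter at most $\exp O(\sqrt{\log|G|}\,)$.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction and Main results}

Throughout, $G$ is a compactly generated locally compact (l.c.) group with left
Haar measure $\lambda$, and $V$ is a compact symmetric neighbourhood of the
identity which generates $G$. \emph{Polynomial growth} means that
$\lambda(V^n)=O(n^d)$ for some $d$. The structure of such groups was determined
by Gromov \cite{Gr} in the discrete case, by Trofimov \cite{Tr} in the totally
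disconnected case and by Losert \cite{Lo1}, \cite{Lo2}, \cite{Lo3} in general.
In \cite{Lo4}\;Th.\,5.5, Losert proves that it is enough to have
$\lambda(V^n)=O(n^d)$ along a subsequence (\emph{near polynomial growth}; see
\cite{VW} for discrete groups). We show that the exponent may grow like
$\log n$. In the following statements $c>0$ is a sufficiently small absolute
constant.

\begin{Thm}\label{thA}
If $\lambda(V^n)\le n^{c\log n}$ holds for infinitely many $n$, then $G$ has
polynomial growth.
\end{Thm}\noindent
Hence the structure theorem \cite{Lo4}\;Th.\,0 and the growth formula
\cite{Lo4}\;Th.\,1.2 hold under this weaker assumption. That is, $G$ has a
maximal compact normal subgroup $C$, the quotient $G/C$ is a closed co-compact
subgroup of a semidirect product of a simply connected nilpotent Lie group and
a compact group, and $\lambda(V^n)$ is of exact order $n^d$ for the integer $d$
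computed there.

If $G$ has a compact open subgroup, a single radius is enough. We call
$(G,K,T)$ a \emph{marked group} if $K$ is a compact open subgroup of $G$ and
$T$ is a compact symmetric generating set with $K\subseteq T=KTK$. We then
normalize $\lambda(K)=1$. For a finitely generated group and $K=\{1\}$, the
number $\lambda(T^n)$ is the size of the ball of radius $n$.

\begin{Thm}\label{thB}
Let $(G,K,T)$ be a marked group with $\lambda(T^n)\le n^{c\log n}$ for some
$n\ge2$. Then $G$ has a compact open normal subgroup with virtually nilpotent
quotient.
\end{Thm}\noindent
In particular, a finitely generated group that is not virtually nilpotent has
more than $n^{c\log n}$ elements in every ball of radius $n\ge2$. The same
lower bound holds in every connected, locally finite, vertex-transitive graph
that does not have polynomial growth (take for $G$ the automorphism group and
for $K$ a vertex stabilizer).

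The closest earlier result is that of Shalom and Tao \cite{ST}, who proved
Theorem\;\ref{thB} for discrete groups with the bound $n^{c(\log\log n)^c}$.
To our knowledge this has remained the best bound for general finitely
generated groups, and no explicit superpolynomial bound was known for general
l.c.\;groups. Ineffective results at one radius follow from the theory of
approximate groups (\cite{BGT}, and \cite{TT} for graphs). Grigorchuk's gap
conjecture predicts a bound $\exp(n^\beta)$. It is known for special classes of
groups (see \cite{Gri}, \cite{EMST}), and we do not prove it here (see
Remark\;\ref{rem}\,(a)).

Both theorems are deduced from the following one, which is not trivial even for
finite groups.

\begin{Thm}\label{thC}
Let $(G,K,T)$ be a marked group with $\lambda(T^n)\le n^{c\log n}$ for some
$n\ge2$. Then there is a series of open subgroups
$G=G_0\trianglerighteq G_1\trianglerighteq\dots\trianglerighteq G_k$ such that
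\begin{enumerate}
\item[(i)] each $G_i$ is generated by $G_i\cap T^n$, and $G_k\subseteq T^n$;
\item[(ii)] for each $i<k$, either $G_i/G_{i+1}$ is abelian or
$G_i=(G_i\cap T^n)\,G_{i+1}$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{corD}
Every connected Cayley graph of a non-abelian finite simple group $G$ has
diameter at most $\exp O(\sqrt{\log|G|}\,)$. In particular, if $G\le\PGL(E)$
for a finite vector space $E$, the diameter is at most $|E|^{O(1)}$.
\end{Cor}\noindent
For classical groups the best general bound was $|E|^{O((\log\dim E)^2)}$
(\cite{HMPQ}). For alternating groups and for groups of bounded rank much better
bounds are known (see \cite{EMST}). The bound $|E|^{O(1)}$ is one of the two
conditions in \cite{EMST}\;Cor.\,1.5. Therefore the conjecture that transitive
permutation groups of degree $m$ have diameter $m^{O(1)}$ now reduces to the
alternating groups.

Section\;1 contains elementary lemmas. In Section\;2 we choose a vector
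$\xi\in L^2(G)$ by a variational principle, so that its orbit is almost harmonic
at all small distances simultaneously. This is the main new step. It plays the
role of the Gleason lemmas in \cite{BGT}, with losses that are polynomial in
$\log\lambda(T^n)$. In Section\;3 we show that near $\xi$ the orbit is close to
a subspace of dimension $O(\log\lambda(T^n)/\log n)$. The use of entropy
increments to control harmonic functions comes from \cite{EK}, \cite{BDKY}, and
the use of covariance operators of cocycles from Ozawa's proof of Gromov's
theorem (\cite{Oz}, also \cite{EO}). Section\;4 proves Theorem\;\ref{thC} by the
shrinking of commutators near the identity, as in the classical proofs of
Jordan's theorem and in \cite{ST}. Section\;5 gives the passage to polynomial
growth.

\section{Preliminaries}

\begin{Lem}\label{le11}
Let $(G,K,T)$ be a marked group.
\\{\rm (i)} \ $\lambda(T^{i+j})\le\lambda(T^i)\,\lambda(T^j)$.
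\\{\rm (ii)} \ If $A$ is compact and symmetric, $K\subseteq A=KAK$ and
$\lambda(A^k)\le k$, then $A^k$ is a subgroup. In particular, $G\ne T^n$ implies
$\lambda(T^n)>n$.
\\{\rm (iii)} \ If $\lambda(T^n)<2^n$, then $G$ is unimodular.
\end{Lem}
\begin{proof}
For a union of left cosets of $K$, the measure is the number of cosets. This
gives (i). In (ii), two consecutive sets among
$K\subseteq A\subseteq\dots\subseteq A^k$ must coincide. For (iii), recall that
the modular function at $x$ is the ratio of the integers $\lambda(KxK)$ and
$\lambda(Kx^{-1}K)$. If it is different from $1$ at some $t\in T$, then for
$x=t^n$ one of these integers is at least $2^n$.
\end{proof}

The next lemma is a form of \cite{Mi}\;L.\,1. Similar versions appear in
\cite{ST} and \cite{EMST}.

\begin{Lem}\label{le12}
Let $K_1$ be a subgroup of $G$, let $Z\supseteq K_1$, and let $S$ be a symmetric
set containing $1$. Put $Z_j=\{x^{-1}zx: x\in S^j,\,z\in Z\}$. If $(Z_q)^q$
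meets fewer than $2^q$ left cosets of $K_1$, then $S$ normalizes
$\langle Z_q\rangle$.
\end{Lem}
\begin{proof}
If $\langle Z_j\rangle=\langle Z_{j+1}\rangle$ for some $j<q$, this group is
normalized by $S$ and equals $\langle Z_q\rangle$. Otherwise choose
$y_j\in Z_j\setminus\langle Z_{j-1}\rangle$ for $1\le j\le q$. The products
$y_q^{e_q}\cdots y_1^{e_1}$ with $e_j\in\{0,1\}$ then lie in $2^q$ different
cosets of $K_1$.
\end{proof}

\begin{Lem}[Dobrowolski \cite{Do}]\label{le13}
If $A\in\GL(k,\Z)$ has an eigenvalue which is not a root of unity, then its
spectral radius $\varrho$ satisfies $\varrho^{8k^2}\ge2$.
\end{Lem}
\begin{proof}
Assume $\varrho^{8k^2}<2$ and take a prime $p$ with $4k<p\le8k$. For
$1\le j\le k$, the integers $\tr A^j$ and $\tr A^{pj}$ are congruent modulo $p$
and have modulus less than $2k$, so they are equal. Thus $A$ and $A^p$ have the
same eigenvalues, and these must be roots of unity.
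\end{proof}

\section{A variational principle}

\begin{varrem}\label{di21}
In this section and the next, $(G,K,T)$ is a marked group and $n$ exceeds a
sufficiently large absolute constant. We put
$$\Phi=\log\lambda(T^n),\qquad \ell=\lceil(\log n)^2\rceil,\qquad
\text{and assume}\quad\log n\le\Phi\le\ell/2\,.$$
Then $G$ is unimodular by Lemma\;\ref{le11}. All implied constants are absolute.
We use without comment that $\ell^{O(\log\ell)}$ is smaller than any fixed
positive power of $n$. Put
$$B=\ell^6,\qquad \sigma_j=2^{-j}n^{-1/10}\quad(0\le j\le2\ell).$$

Let $\pi$ be the left regular representation on the real space
$\Cal H=L^2(G)$, and let $\Cal H^K$ be the subspace of $K$-fixed vectors. For
$\eta\in\Cal H^K$ put $b_\eta(x)=\pi(x)\eta-\eta$. Then
$b_\eta(xy)=b_\eta(x)+\pi(x)b_\eta(y)$. The function $\nm{b_\eta}$ is symmetric,
subadditive and $K$-bi-invariant, and it vanishes on $K$.
\end{varrem}

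\begin{Pro}\label{pr22}
There are $\xi\in\Cal H^K$ and a finite symmetric $K$-bi-invariant measure $\nu$
on $T^n$ such that $b=b_\xi$ and $\Delta=\int(1-\pi(y))\,d\nu(y)$ have the
following properties.
\\{\rm (i)} \ $\nm b\le3$ on $G$, \ $\nm b\le n^{-1/5}$ on $T$, \ $\nm b>1$
outside $T^n$.
\\{\rm (ii)} \ $\nm{\Delta\xi}\le B$, \ $\int\nm b^2d\nu\le B$, \
$\int\nm b^4d\nu\le B\sigma_0^2$.
\\{\rm (iii)} \ Let $0\le j\le2\ell$, let $\nm{b(g)}\le\sigma_j/\ell$, and let
$f\ge0$ be continuous on $G$. Then there is $y\in G$ with
$$\nm{b(y)}\le\sqrt{2\ell}\,\sigma_j\,,\qquad
f(gy)+f(y)\le4\sigma_j\Bigl(\int f^2d\nu\Bigr)^{1/2}.$$
\end{Pro}
\begin{proof}
($\alpha$) \,Since $\Phi\le\ell/2$, there are $1\le k_0<n/2$ and $1\le k<\ell$
with
$$\lambda(T^{k_0+1})\le e^{2\ell/n}\lambda(T^{k_0}),\qquad
\lambda(T^{k+1})\le e\,\lambda(T^k).$$
Let $\xi_0$ be the indicator function of $T^{k_0}$, scaled to have norm $1$.
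Then $\nm{b_{\xi_0}}^2\le5\ell/n$ on $T$ and $\nm{b_{\xi_0}}=\sqrt2$ outside
$T^n$. Let $\omega$ be the uniform probability measure on $T^{k+1}$. For
$\eta\in\Cal H^K$ define
\begin{align*}
Z_j(\eta)&=\int_{T^n}\exp\bigl(-\nm{b_\eta(y)}^2/\sigma_j^2\bigr)\,d\lambda(y),\\
F(\eta)&=\sum_{j=0}^{2\ell}\log Z_j(\eta)-\sqrt n\int\nm{b_\eta}^2d\omega
-\ell^3\nm{\eta-\xi_0}^2 .
\end{align*}
The integrals are finite sums over double cosets of $K$, and
$1\le Z_j\le e^\Phi$. Each function $\eta\mapsto\nm{b_\eta(y)}^2$ is weakly lower
semicontinuous. Hence $F$ is weakly upper semicontinuous, and it tends to
$-\infty$ with $\nm\eta$. So $F$ attains its maximum at some $\xi$.

We have $F(\xi_0)\ge-5\ell^3/\sqrt n\ge-1$ and $\sum_j\log Z_j\le2\ell^2-1$.
Therefore
$$\sqrt n\int\nm b^2d\omega+\ell^3\nm{\xi-\xi_0}^2\le2\ell^2 .$$
In particular $\nm{\xi-\xi_0}\le1/10$, which gives the first and the last
assertion of (i). For $t\in T$, average the inequality
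$\nm{b(t)}^2\le2\nm{b(ty)}^2+2\nm{b(y)}^2$ over $y\in T^k$. This gives
$\nm{b(t)}^2\le4e\int\nm b^2d\omega\le n^{-2/5}$ and proves (i).

\smallskip\noindent
($\beta$) \,Let $\gamma_j$ be the probability measure on $T^n$ with density
$\exp(-\nm b^2/\sigma_j^2)/Z_j(\xi)$, and put
$$\nu=\sum_{j=0}^{2\ell}\sigma_j^{-2}\gamma_j+\sqrt n\,\omega\,.$$
This measure is symmetric and $K$-bi-invariant. The derivative of $F$ at $\xi$
in the direction $\eta\in\Cal H^K$ is
$$-2\int\langle b,b_\eta\rangle\,d\nu-2\ell^3\langle\xi-\xi_0,\eta\rangle
=-4\langle\Delta\xi,\eta\rangle-2\ell^3\langle\xi-\xi_0,\eta\rangle .$$
It vanishes, and $\Delta\xi\in\Cal H^K$. So
$\Delta\xi=-\frac12\ell^3(\xi-\xi_0)$. Hence $\nm{\Delta\xi}\le\ell^3/20$ and
$\int\nm b^2d\nu=2\langle\Delta\xi,\xi\rangle\le\ell^3$.

The set where $\nm b\le\ell\sigma_0$ thus contributes at most $\ell^5\sigma_0^2$
to $\int\nm b^4d\nu$. By (i), this set contains the support of $\omega$. On its
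complement, $\sigma_j^{-2}\gamma_j$ contributes at most
$\sigma_j^2e^\Phi\sup_{u\ge\ell}u^4e^{-u^2}\le\sigma_j^2$. This proves (ii).

\smallskip\noindent
($\gamma$) \,Put $Y=\{y:\nm{b(y)}^2\le2\ell\sigma_j^2\}$. Then
$\gamma_j(Y)\ge1-e^{\Phi-2\ell}\ge1/2$. For $y\in Y$ and $g$ as in (iii) we have
$\nm{b(gy)}^2\le\nm{b(y)}^2+\sigma_j^2\le1$. So $gy\in T^n$, and the density of
$\gamma_j$ at $y$ is at most $e$ times its density at $gy$. It follows that
$$\int_Y\bigl(f(gy)^2+f(y)^2\bigr)\,d\gamma_j(y)\le(e+1)\int f^2d\gamma_j
\le4\sigma_j^2\int f^2d\nu\,.$$
Hence $f(gy)^2+f(y)^2\le8\sigma_j^2\int f^2d\nu$ for some $y\in Y$, which gives
(iii).
\end{proof}

\section{Finite-dimensional approximation}

We keep $\xi,\,b,\,\nu,\,\Delta$ from Proposition\;\ref{pr22}. For operators,
$\nm\cdot$, $\nm\cdot_1$ and $\nm\cdot_2$ denote the operator norm, the trace
norm and the Hilbert--Schmidt norm. The aim of this section is the following
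result.

\begin{Pro}\label{pr31}
There is an orthogonal projection $P$ on $\Cal H$, commuting with $\pi(K)$, with
the following properties.
\\{\rm (i)} \ If $e^{-\ell}\le\tau\le n^{-1/9}$ and $\nm{b(g)}\le\tau$, then
$$\nm{\pi(g)P-P\pi(g)}\le\ell^{-3},\qquad\nm{(1-P)\,b(g)}\le\ell^{-3}\tau .$$
{\rm (ii)} \ The range of $P$ is spanned by the vectors $Pb(x)$, $x\in T^n$.
\\{\rm (iii)} \ The rank $D$ of $P$ is at most $C_0\,\Phi/\log n$, where $C_0$
is an absolute constant.
\end{Pro}

\begin{varrem}\label{di32}
Let $(X_t)_{t\ge0}$ be the continuous time random walk on $G$ with generator
$\Cal Lf(x)=\int(f(xy)-f(x))\,d\nu(y)$, where $X_0$ is uniform in $K$. The law
of $X_t$ is $K$-bi-invariant, and $\E\,\pi(X_t)=e^{-t\Delta}$ on $\Cal H^K$. We
only use times $t\le t_1$, where
$$t_0=n^{-1/6},\qquad t_1=n^{-1/12}.$$
Put
\begin{gather*}
m_t=\E\,b(X_t),\qquad \Sigma_t=\E\,b(X_t)\otimes b(X_t),\\
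Q_0=\int b\otimes b\,d\nu,\qquad
Q_t=\frac1t\int_0^t\E\,\pi(X_u)Q_0\pi(X_u)^{-1}du\,.
\end{gather*}
The operators $Q_t$ are positive, commute with $\pi(K)$ and have trace at most
$B$. Also $Q_t\to Q_0$ in trace norm as $t\to0$. Let $\h(t)$ be the Shannon
entropy of the coset $X_tK$, and put $\delta(t)=\h(t)-\h(t/2)$.
\end{varrem}

\begin{Lem}\label{le33}
For $0<s,t\le t_1$ we have
\begin{gather}
\E\nm{b(X_t)}^2\le7Bt,\qquad\E\nm{b(X_t)}^4=O\bigl(B^2t(t+\sigma_0^2)\bigr),
\label{e1}\\
\nm{\Sigma_t-tQ_t}_1=O(B^{3/2}t^{3/2}),\label{e2}\\
\nm{m_t}\le Bt,\qquad\E\nm{(\pi(X_s)-1)m_t}^2\le2B^2st,\label{e3}\\
\int\nm{\pi(y)Q_t\pi(y)^{-1}-Q_t}_2^2\,d\nu(y)\le2B^2/t\,.\label{e4}
\end{gather}
Moreover, $\h$ is non-decreasing and concave, and $\h(t_1)\le5\Phi$.
\end{Lem}
\begin{proof}
($\alpha$) \,The cocycle identity gives $\Cal Lb(x)=-\pi(x)\Delta\xi$, which has
norm at most $B$. For vectors $u,v$ we have
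$$\nm{u+v}^4\le\nm u^4+4\nm u^2\langle u,v\rangle+10\nm u^2\nm v^2+2\nm v^4 .$$
Using Proposition\;\ref{pr22}\,(i),\,(ii), we obtain
\begin{gather*}
\Cal L\nm b^2\le7B,\qquad\Cal L\nm b^4\le22B\nm b^2+2B\sigma_0^2,\\
\nm{\Cal L(b\otimes b)(x)-\pi(x)Q_0\pi(x)^{-1}}_1\le2B\nm{b(x)}.
\end{gather*}
Integration along the walk gives \eqref{e1} and \eqref{e2}.

We have $m_t=(e^{-t\Delta}-1)\xi$, and $\Delta\ge0$. The spectral theorem gives
$\nm{m_t}\le t\nm{\Delta\xi}$ and
$\langle\Delta m_t,m_t\rangle\le t\nm{\Delta\xi}^2$. The expectation in
\eqref{e3} equals
$2\langle(1-e^{-s\Delta})m_t,m_t\rangle\le2s\langle\Delta m_t,m_t\rangle$. This
proves \eqref{e3}.

Let $\widetilde\Delta A=\int(A-\pi(y)A\pi(y)^{-1})\,d\nu(y)$. This is a positive
operator on the space of Hilbert--Schmidt operators, and
$Q_t=\frac1t\int_0^te^{-u\widetilde\Delta}Q_0\,du$. The left side of \eqref{e4}
is $2\langle\widetilde\Delta Q_t,Q_t\rangle$. It is at most
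$2\nm{Q_0}_2^2/t$, since $(1-e^{-u})^2\le u$ for $u\ge0$.

\smallskip\noindent
($\beta$) \,Stop the walk at the first time when $\nm{b(X_u)}>1$. Since
$\Cal L\nm b^2\le7B$, this happens by time $t_1$ with probability at most
$7Bt_1\le1/2$. The walk lies in $T^n$ before this time, and in $T^{2n}$ at this
time. Restart the procedure from the position reached, and continue. By the
strong Markov property, $X_{t_1}\in T^{2nN}$ for a random $N\in\N$ which exceeds
$i$ with probability at most $2^{-i}$. Thus $\E N\le2$, and so $N$ has entropy at
most $2\log2$. By Lemma\;\ref{le11}\,(i),
$\h(t_1)\le2\log2+2\Phi\,\E N\le5\Phi$.

The cosets $X_uK$ form a Markov chain, and the mutual information of $X_sK$ and
$X_{s+t}K$ is $\h(s+t)-\h(t)$. This is non-negative, and it is non-increasing in
$t$ by the data processing inequality. So $\h$ is non-decreasing and concave.
\end{proof}

The next lemma is an inequality of Cram\'er--Rao type. Let $M=2^m$ be the least
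power of $2$ exceeding $\ell^{80}$.

\begin{Lem}\label{le34}
If $t_0\le t\le t_1$, \ $0\le s\le t/M$ and $\ell^{-12}\le\theta\le1$, then
$$\tr\bigl((Q_t+\theta)^{-1}Q_s\bigr)\le8\,\delta(t)+1\le25\,\ell\,.$$
\end{Lem}
\begin{proof}
The second inequality follows from $\delta(t)\le5\Phi$. For the first, we may
assume $s>0$ by continuity. Put
$$A=\frac1{2t}(Q_t+\theta)^{-1},\qquad\phi(y,x)=\langle Ab(y),b(x)\rangle .$$
Then $\nm A\le1/(\theta t)$, and $\phi(y,x)$ depends only on $yK$ and $xK$. Let
$Y,Z,X'$ be independent with the laws of $X_s,\,X_{t-s},\,X_t$. The mutual
information of $YK$ and $YZK$ is $\h(t)-\h(t-s)$, which is at most
$2s\,\delta(t)/t$ by concavity. We apply the variational (Donsker--Varadhan)
inequality for relative entropy to the function $\min(\phi,1)$. Since
$e^{\min(u,1)}\le1+u+u^2$ for all real $u$, this gives
\begin{equation}\label{e5}
\frac{2s}t\,\delta(t)\ \ge\ \E\min(\phi(Y,YZ),1)-\E\,\phi(Y,X')
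-\E\,\phi(Y,X')^2 .
\end{equation}
We have $\phi(Y,YZ)=\phi_1+\phi_2$, where
$$\phi_1=\langle Ab(Y),b(Y)\rangle,\qquad\phi_2=\langle Ab(Y),\pi(Y)b(Z)\rangle.$$
As $u-\frac12\le\min(u^2,u^4)$ for all real $u$,
$$\min(\phi_1+\phi_2,1)\ge\phi_1+\phi_2-\phi_1^2-\phi_2^4 .$$
We estimate the resulting terms by \eqref{e1}--\eqref{e3}, using the independence
of $Y,Z,X'$ and $\sigma_0^2\le t$:
\begin{align*}
\E\,\phi_1&=\tr(A\Sigma_s)=s\tr(AQ_s)+O\bigl(\nm AB^{3/2}s^{3/2}\bigr),\\
\E\,\phi_2&=\E\langle Ab(Y),(\pi(Y)-1)m_{t-s}\rangle+\langle Am_s,m_{t-s}\rangle
=O\bigl(\nm AB^2s\sqrt t\,\bigr),\\
\E\,\phi_1^2&=O\bigl(\nm A^2B^2s(s+\sigma_0^2)\bigr),\\
\E\,\phi_2^4&=O\bigl(\nm A^4B^4s(s+\sigma_0^2)\,t^2\bigr),\\
\E\,\phi(Y,X')&=\langle Am_s,m_t\rangle=O\bigl(\nm AB^2st\bigr),\\
\E\,\phi(Y,X')^2&=\tr(A\Sigma_sA\Sigma_t)
=st\tr(AQ_sAQ_t)+O\bigl(\nm A^2B^{5/2}st^{3/2}\bigr).
\end{align*}
Every error term is $O(\eps_0s/t)$, where
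$$\eps_0=\frac{B^4}{\theta^4}\Bigl(\sqrt t+\frac{s+\sigma_0^2}t\Bigr)
\le\ell^{72}\bigl(n^{-1/24}+\ell^{-80}+n^{-1/30}\bigr)\le2\ell^{-8}.$$
Furthermore $tAQ_tA\le A/2$, so $st\tr(AQ_sAQ_t)\le\frac s2\tr(AQ_s)$. Now
\eqref{e5} gives
$$\frac{2s}t\,\delta(t)\ge\frac s2\tr(AQ_s)-O(\eps_0s/t).$$
Multiplying by $4t/s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition\;\ref{pr31}]
($\alpha$) \,Put $\theta=\ell^{-10}$ and $Q=Q_{t_0}$. At most $B/\theta$
eigenvalues of $Q$ lie in $[\theta,2\theta]$. So this interval contains an open
interval of length $\theta^2/2B$ free of eigenvalues. Let $P$ be the spectral
projection of $Q$ for the eigenvalues above this gap. It has finite rank $D$ and
commutes with $\pi(K)$. Comparing matrix entries in an eigenbasis of $Q$ gives
$$\nm{\pi(g)P-P\pi(g)}\le2B\theta^{-2}f(g),\qquad\text{where}\quad
f(g)=\nm{\pi(g)Q\pi(g)^{-1}-Q}_2\,.$$

Let $g$ and $\tau$ be as in (i). We have $f(g)\le f(gy)+f(y)$ for all $y$. Hence
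Proposition\;\ref{pr22}\,(iii) with $j=0$, together with \eqref{e4}, gives
$f(g)\le6B\sigma_0t_0^{-1/2}=6Bn^{-1/60}$. Therefore
\begin{equation}\label{e6}
\nm{\pi(g)P-P\pi(g)}\le n^{-1/70}\le\ell^{-3}.
\end{equation}

Next put $f_1(y)=\nm{(1-P)b(y)}$. Since $1-P\le3\theta(Q+\theta)^{-1}$,
Lemma\;\ref{le34} with $s=0$ gives
$$\int f_1^2\,d\nu=\tr\bigl((1-P)Q_0\bigr)\le75\,\ell^{-9}.$$
From $b(g)=b(gy)-\pi(g)b(y)$ and \eqref{e6} we get
$$f_1(g)\le f_1(gy)+f_1(y)+n^{-1/70}\nm{b(y)}\qquad\text{for all }y.$$
Choose $j$ with $\ell\tau\le\sigma_j\le2\ell\tau$ and apply
Proposition\;\ref{pr22}\,(iii) to $f_1$. This gives
$f_1(g)=O(\ell^{-7/2}\tau)$, so $f_1(g)\le\ell^{-3}\tau$. Thus (i) holds.

\smallskip\noindent
($\beta$) \,Suppose that a unit vector $v$ in the range of $P$ is orthogonal to
$b(T^n)$. Since $\nm b>1$ outside $T^n$, \eqref{e1} gives
$$\langle\Sigma_{t_0}v,v\rangle\le\E\nm{b(X_{t_0})}^4=O(B^2t_0^2).$$
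But $\langle\Sigma_{t_0}v,v\rangle\ge\theta t_0/2$ by \eqref{e2}. This
contradiction proves (ii).

\smallskip\noindent
($\gamma$) \,Put $u_k=2^kt_0$ and $p=\lfloor\frac1{12}\log_2n\rfloor$, so that
$u_p\le t_1$. Let $\rho_1(k)\ge\rho_2(k)\ge\dots$ be the eigenvalues of
$Q_{u_k}$. For $m\le k\le p$, Lemma\;\ref{le34} with $s=t_0$ implies
$Q\le25\ell\,(Q_{u_k}+\ell^{-12})$. Since $\rho_D(0)\ge\ell^{-10}$, the min-max
principle gives
\begin{equation}\label{e7}
\ell^{-12}\le\rho_i(k)\le\ell^6\qquad(1\le i\le D,\ \ m\le k\le p).
\end{equation}
For positive trace class operators $Q',Q''$ with decreasing eigenvalues
$\rho_i',\rho_i''$ and for $\vartheta>0$, we have
$$\tr\bigl((Q'+\vartheta)^{-1}Q''\bigr)\ge\sum_i\frac{\rho_i''}{\rho_i'+\vartheta}\,.$$
This is von Neumann's trace inequality for $Q''$ and
$\vartheta^{-1}-(Q'+\vartheta)^{-1}$. Now let $2m<k\le p$ and apply
Lemma\;\ref{le34} with $t=u_k$, $s=u_{k-m}$ and the parameter $\ell^{-12}$. By
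\eqref{e7},
$$8\,\delta(u_k)+1\ge\sum_{i=1}^D\frac{\rho_i(k-m)}{2\rho_i(k)}
\ge\frac12\sum_{i=1}^D\bigl(1+\log\rho_i(k-m)-\log\rho_i(k)\bigr).$$
We sum over $k$. Both sides telescope, and $m=O(\log\ell)$, so that
$$40\,\Phi+p\ge\frac D2\,\bigl(p-2m-18\,m\log\ell\bigr)\ge\frac{Dp}4\,.$$
Since $\Phi\ge\log n$, this proves (iii).
\end{proof}

\section{Subnormal series}

\begin{proof}[Proof of Theorem\;\ref{thC}]
We use induction on $n$. If $G=T^n$, the series with $k=0$ will do. Otherwise
Lemma\;\ref{le11}\,(ii) gives
$$\log n<\Phi=\log\lambda(T^n)\le c\,(\log n)^2 .$$
So $\log n>1/c$, and the assumptions of \ref{di21} hold if $c$ is small. Take
$b$ and $P$ from Propositions\;\ref{pr22} and \ref{pr31}. Then
$D\le C_0c\log n\le\log n$. Put
$$\eps=\ell^{-3},\qquad q=\ell^2,\qquad\alpha(g)=\nm{(\pi(g)-1)P}\,.$$
Note that $\alpha(g^{-1})=\alpha(g)$.

\smallskip\noindent
($\alpha$) \,Let $K_1=\{k\in K:\alpha(k)=0\}$. Choose $x_1,\dots,x_D\in T^n$ such
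that the vectors $Pb(x_i)$ span the range of $P$. For $k\in K$ we have
$\pi(k)Pb(x_i)=Pb(kx_i)$. Hence $K_1$ contains every $k\in K$ that fixes all the
cosets $x_iK$. As $K$ permutes the $e^\Phi$ cosets in $T^n$, the subgroup $K_1$
is open and of index at most $e^{D\Phi}$ in $K$. Therefore
\begin{equation}\label{e8}
\{g:\nm{b(g)}\le1\}\subseteq T^n\quad\text{meets fewer than $2^q$ left cosets
of }K_1 .
\end{equation}

Let $e^{-\ell}\le\tau\le n^{-1/9}$. If $\nm{b(x)}\le\tau$ and $z$ is arbitrary,
then
\begin{equation}\label{e9}
\alpha(x^{-1}zx)\le\alpha(z)+2\eps,\qquad
\nm{b(x^{-1}zx)}\le\nm{b(z)}+(\alpha(z)+2\eps)\,\tau .
\end{equation}
Indeed, the left sides are $\nm{(\pi(z)-1)\pi(x)P}$ and
$\nm{b(z)+(\pi(z)-1)b(x)}$, and Proposition\;\ref{pr31}\,(i) applies.

If $\nm{b(x)},\nm{b(y)}\le\tau$ and $\alpha(x),\alpha(y)\le a$, then the
commutator $z=x^{-1}y^{-1}xy$ satisfies
\begin{equation}\label{e10}
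\alpha(z)\le2a^2+4\eps,\qquad\nm{b(z)}\le2(a+2\eps)\,\tau .
\end{equation}
To see this, apply the operator
$$\pi(yx)(\pi(z)-1)=(\pi(x)-1)(\pi(y)-1)-(\pi(y)-1)(\pi(x)-1)$$
to $P$ and to $\xi$. In each product insert $P+(1-P)$ between the two factors,
and use Proposition\;\ref{pr31}\,(i).

\smallskip\noindent
($\beta$) \,Define
$$a_i=2^{-i-3}+12\eps,\qquad\tau_0=n^{-1/7},\qquad\tau_{i+1}=2qa_i\tau_i\,.$$
The factor $2qa_i$ is always at most $q$, and it is at most $1/2$ when
$2^i\ge q$. Hence $\tau_i\to0$, and $q\tau_i\le n^{-1/9}$ for all $i$. Let $I$ be
the first index with $\tau_I\le e^{-\ell}$. We construct symmetric sets
$S_0,\dots,S_I$ containing $K_1$ such that
\begin{equation}\label{e11}
\alpha\le a_i\quad\text{and}\quad\nm b\le\tau_i\quad\text{on }S_i\,.
\end{equation}
The groups $H_i=\langle S_i\rangle$ are then open, and $S_i\subseteq T^n$.

Put $r=\lfloor n^{1/20}\rfloor$ and
$$S_0=\{x^{-1}zx:\ x\in T^q,\ z\in T^{2r},\ \alpha(z)\le1/10\}.$$
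On $S_0$ we have $\nm b\le(2r+2q)n^{-1/5}\le\tau_0$, and
$\alpha\le1/10+2\eps\le a_0$ by \eqref{e9}. Since $\nm b\le1$ on $(S_0)^q$,
Lemma\;\ref{le12} and \eqref{e8} show that $H_0$ is normal in $G$.

For $i<I$, let $S_{i+1}$ consist of the elements $x^{-1}zx$, where
$x\in(S_i)^q$ and $z$ is an element of $K_1$ or a commutator of two elements of
$S_i$. We use \eqref{e10} with $\tau=\tau_i$ and \eqref{e9} with
$\tau=q\tau_i$. As $a_i\le1/4$, we get on $S_{i+1}$
$$\alpha\le2a_i^2+6\eps\le a_{i+1},\qquad
\nm b\le2(a_i+2\eps)\tau_i+a_{i+1}q\tau_i\le\tau_{i+1}\,.$$
So \eqref{e11} holds. By Lemma\;\ref{le12} and \eqref{e8} again, $H_{i+1}$ is a
normal subgroup of $H_i$. The quotient is abelian, since its generators commute.

Finally, $S_I$ is contained in $A=\{g:\nm{b(g)}\le e^{-\ell}\}$. For
$k=\lambda(T^n)\le e^\ell$ we have $A^k\subseteq T^n$. By
Lemma\;\ref{le11}\,(ii), $A^k$ is a group. Hence $H_I\subseteq T^n$.

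\smallskip\noindent
($\gamma$) \,Let $\overline T$ be the image of $T$ in the discrete group $G/H_0$.
If $x,y\in T^r$ lie in different cosets of $H_0$, then $\alpha(x^{-1}y)>1/10$. By
Proposition\;\ref{pr31}\,(i),
$$\nm{P\pi(x)P-P\pi(y)P}\ge\alpha(x^{-1}y)-2\eps>1/20\,.$$
The operators $P\pi(x)P$ lie in the unit ball of a normed space of dimension
$D^2$. Comparing volumes gives $|\overline T^{\,r}|\le41^{D^2}$. If
$c\le1/(2000\,C_0^2)$, it follows that
\begin{equation}\label{e12}
\log|\overline T^{\,r}|\le4D^2\le4C_0^2c^2(\log n)^2\le c\,(\log r)^2 .
\end{equation}
Since $2\le r<n$, the induction hypothesis applies to the marked group
$(G/H_0,\{1\},\overline T)$ with radius $r$. Let
$G=G_0\trianglerighteq\dots\trianglerighteq G_k$ be the preimage of the
resulting series. Each $G_i$ is generated by $S_0$ and $G_i\cap T^r$, the factors
satisfy (ii), and $G_k=(G_k\cap T^r)H_0$. Appending
$H_0\trianglerighteq\dots\trianglerighteq H_I$ gives the required series.
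\end{proof}

\begin{proof}[Proof of Corollary\;\ref{corD}]
Take $K=\{1\}$, any symmetric generating set $T\ni1$, and
$n=\lceil\exp\sqrt{c^{-1}\log|G|}\,\rceil$. Then $|G|\le n^{c\log n}$. In the
series of Theorem\;\ref{thC}, either the last term is $G$, or one factor is the
non-abelian group $G/\{1\}$. In both cases $G=T^n$. For the second assertion,
note that $\log|\PGL(E)|\le(\log|E|)^2/\log2$.
\end{proof}

\section{Passage to polynomial growth}

Under a hypothesis at one radius, the theorems of Milnor \cite{Mi} and Wolf
\cite{Wo} cannot be quoted directly. We use a quantitative form of their argument
(compare \cite{ST}). In each of the next two proofs the constant $c$ is decreased
by an absolute factor.

\begin{proof}[Proof of Theorem\;\ref{thB}]
($\alpha$) \,If $G=T^n$, then $G$ is compact. Otherwise $n$ is large, as in
Section\;4. With $\ell$ as in \ref{di21} we have $\lambda(T^n)<2^\ell$. Put
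$L=\lfloor\sqrt n\rfloor$. After dividing $c$ by $5$, we can apply
Theorem\;\ref{thC} with radius $L$. We refine the abelian factors by adjoining
elements of $T^L$ one at a time. This gives a series of open subgroups, each
generated by its intersection with $T^L$, whose last term is compact. Each factor
$H/H'$ is either finite, or infinite cyclic and generated by the image of some
$t\in T^L$.

There are fewer than $\ell$ infinite factors. Otherwise take such generators
$t_1,\dots,t_\ell$, in ascending order, and consider the $2^\ell$ products
$t_\ell^{e_\ell}\cdots t_1^{e_1}\in T^n$ with $e_i\in\{0,1\}$. If $w,w'$ are two
of them, then $w^{-1}w'$ has non-trivial image in one of the infinite cyclic
factors, so $w^{-1}w'\notin K$. This contradicts $\lambda(T^n)<2^\ell$.

We prove the assertion for all terms of the series, going upwards. Assume that it
holds for $H'$. Finitely generated virtually nilpotent groups have a maximal
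finite normal subgroup. Hence $H'$ has a maximal compact normal subgroup $C$,
which is open and normal in $H$. We show that $\Gamma=H/C$ is virtually
nilpotent. This is clear when $H/H'$ is finite, so let
$H=\langle H',t\rangle$ with $H/H'\cong\Z$ and $t\in T^L$.

Let $F$ be the Fitting subgroup of $\Gamma'=H'/C$. It is nilpotent, of finite
index in $\Gamma'$ and normal in $\Gamma$. Modulo torsion, $F/[F,F]\cong\Z^k$,
and $k\le\ell$ since the Hirsch length of $\Gamma'$ is at most $\ell$. Let
$A\in\GL(k,\Z)$ describe the action of $t$. If all eigenvalues of $A$ are roots
of unity, then some power of $t$ acts unipotently on all lower central factors of
$F$. In this case $\Gamma$ is virtually nilpotent. Otherwise the spectral radius
of $A$ satisfies $\varrho^{8k^2}\ge2$ by Lemma\;\ref{le13}. We show that this is
impossible.

\smallskip\noindent
($\beta$) \,The group $\Gamma/F$ is virtually cyclic, so
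$H^2(\Gamma/F,\C^k)=0$. Hence the homomorphism $F\to\Z^k\subseteq\C^k$ extends to
a cocycle on $\Gamma$. Thus $\Gamma$ acts affinely on $\C^k$, with $F$ acting by
translations that span $\C^k$. Choose $j\ge1$ such that $t^j$ is central in
$\Gamma/F$, and an eigenvalue $\zeta$ of $A^j$ of modulus $\varrho^j$. The action
passes to the non-zero space $E=\C^k/(A^j-\zeta)\C^k$. Its linear part has finite
image in $\PGL(E)$. So, for a suitable Hermitian norm, $H$ acts on $E$ by
similarities. Here $H'$ acts by isometries without a common fixed point, and $t$
has ratio $\varrho$.

The element $u=t^{-24k^2}$ has ratio at most $1/8$. Let $x_0$ be its fixed point.
Choose $a\in H'\cap T^L$ such that $R=|ax_0-x_0|$ is maximal. Then $R>0$. The
compact group $K\cap H$ is contained in $H'\cap T^L$. It fixes the barycentre $y$
of the finite orbit $(K\cap H)x_0$, and $|y-x_0|\le R$. The maps $u$ and $au$ send
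the ball of radius $2R$ about $x_0$ into two disjoint balls inside it. So the
$2^\ell$ words of length $\ell$ in $u$ and $au$ send $y$ to different points, and
therefore lie in different cosets of $K$. They belong to
$T^{\ell(24\ell^2+1)L}\subseteq T^n$. This contradicts $\lambda(T^n)<2^\ell$.
\end{proof}

\begin{proof}[Proof of Theorem\;\ref{thA}]
($\alpha$) \,Let $G^0$ be the identity component. Choose an open subgroup $U$ of
$G$ such that $K=U/G^0$ is compact. Let $\overline V$ be the image of $V$ in
$G/G^0$, and put $T=K\overline VK$. Then $(G/G^0,K,T)$ is a marked group, and
$T\subseteq\overline V^{\,k}$ for some $k$. The cosets of $K$ in $T^j$ have
representatives $x\in V^{kj}$, and the corresponding sets $x(V\cap U)$ are
disjoint. So the number of these cosets is at most
$\lambda(V^{kj+1})/\lambda(V\cap U)$. Take $j=\lfloor(n-1)/k\rfloor$ for a large
$n$ as in the hypothesis. After halving $c$, Theorem\;\ref{thB} applies to
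$G/G^0$. Hence $G$ has an open normal subgroup $H$ such that $H/G^0$ is compact
and $G/H$ is virtually nilpotent.

\smallskip\noindent
($\beta$) \,By hypothesis $G$ does not have exponential growth. In particular it
is amenable. Factoring a compact normal subgroup or passing to a closed
co-compact subgroup does not change the growth (\cite{Gu}\;Th.\,I.3,\,I.4). The
maximal compact normal subgroup of $H$ (\cite{Lo4}\;L.\,1.7) is normal in $G$,
and the quotient is a Lie group by Yamabe's theorem. So we may assume that $G$ is
a Lie group and that $G/G^0$ is virtually nilpotent.

Let $R$ be the solvable radical of $G^0$. By amenability, $S=G^0/R$ is compact
semisimple. Let $Z$ be the centralizer of $S$ in $G/R$. As $S$ has finite centre
and finite outer automorphism group, $Z$ is discrete and co-compact. It is a
central extension of a subgroup of $G/G^0$, hence virtually nilpotent. The
preimage of a nilpotent subgroup of finite index in $Z$ is a closed co-compact
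solvable subgroup of $G$. By a theorem of Guivarc'h (\cite{Gu}\;Sec.\,III), a
compactly generated solvable l.c.\;group has either polynomial or exponential
growth. It follows that $G$ has polynomial growth.
\end{proof}

\begin{Rems}\label{rem}
(a) \ The gap conjecture is not reached by this argument. The bound
$n^{c\log n}$ is forced in \eqref{e12}. A separated set of rotations in dimension
$D$ may have $\exp(O(D^2))$ elements, and $D$ may be of order $\Phi/\log n$. So
the induction gains only as long as $\Phi$ is a small multiple of $(\log n)^2$.
We do not know how to pass this point, even when the growth bound is assumed for
all $n$.

\smallskip\noindent
(b) \ One radius is not enough in Theorem\;\ref{thA}, even if $\lambda(V)=1$. For
fixed $n$ and a sufficiently small Riemannian ball $V$ in $\mathrm{SL}(2,\R)$,
the ratio $\lambda(V^n)/\lambda(V)$ is close to $n^3$, although this group has
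exponential growth.

\smallskip\noindent
(c) \ The proofs of Theorems\;\ref{thB} and \ref{thC} and of
Corollary\;\ref{corD} use neither Gromov's theorem, nor the solution of Hilbert's
fifth problem, nor the classification of finite simple groups. The constant $c$
is effectively computable.
\end{Rems}

\begin{thebibliography}{HMPQ}
\bibitem[BDKY]{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin,
\emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015),
2332--2373.
\bibitem[BGT]{BGT} E. Breuillard, B. Green, T. Tao, \emph{The structure of
approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.
\bibitem[Do]{Do} E. Dobrowolski, \emph{On the maximal modulus of conjugates of an
algebraic integer}, Bull. Acad. Polon. Sci. 26 (1978), 291--292.
\bibitem[EMST]{EMST} S. Eberhard, E. Maini, L. Sabatini, G. Tracey,
\emph{Diameter bounds for arbitrary finite groups and applications},
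arXiv:2604.15303.
\bibitem[EK]{EK} A. Erschler, A. Karlsson, \emph{Homomorphisms to $\R$
constructed from random walks}, Ann. Inst. Fourier 60 (2010), 2095--2113.
\bibitem[EO]{EO} A. Erschler, N. Ozawa, \emph{Finite-dimensional representations
constructed from random walks}, Comment. Math. Helv. 93 (2018), 555--586.
\bibitem[Gri]{Gri} R. Grigorchuk, \emph{On the gap conjecture concerning group
growth}, Bull. Math. Sci. 4 (2014), 113--128.
\bibitem[Gr]{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding
maps}, Publ. Math. IH\'ES 53 (1981), 53--78.
\bibitem[Gu]{Gu} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des
fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.
\bibitem[HMPQ]{HMPQ} Z. Halasi, A. Mar\'oti, L. Pyber, Y. Qiao, \emph{An improved
diameter bound for finite simple groups of Lie type}, Bull. London Math. Soc. 51
(2019), 645--657.
\bibitem[Lo1]{Lo1} V. Losert, \emph{On the structure of groups with polynomial
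growth}, Math. Z. 195 (1987), 109--117.
\bibitem[Lo2]{Lo2} V. Losert, \emph{On the structure of groups with polynomial
growth II}, J. London Math. Soc. 63 (2001), 640--654.
\bibitem[Lo3]{Lo3} V. Losert, \emph{On the structure of groups with polynomial
growth III}, J. Algebra 554 (2020), 1--40.
\bibitem[Lo4]{Lo4} V. Losert, \emph{On the structure of groups with polynomial
growth IV}, arXiv preprint, April 2021.
\bibitem[Mi]{Mi} J. Milnor, \emph{Growth of finitely generated solvable groups},
J. Differential Geom. 2 (1968), 447--449.
\bibitem[Oz]{Oz} N. Ozawa, \emph{A functional analysis proof of Gromov's
polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 549--556.
\bibitem[ST]{ST} Y. Shalom, T. Tao, \emph{A finitary version of Gromov's
polynomial growth theorem}, Geom. Funct. Anal. 20 (2010), 1502--1547.
\bibitem[TT]{TT} R. Tessera, M. Tointon, \emph{A finitary structure theorem for
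vertex-transitive graphs of polynomial growth}, Combinatorica 41 (2021),
263--298.
\bibitem[Tr]{Tr} V. I. Trofimov, \emph{Graphs with polynomial growth}, Math.
USSR-Sb. 51 (1985), 405--417.
\bibitem[VW]{VW} L. van den Dries, A. J. Wilkie, \emph{Gromov's theorem on groups
of polynomial growth and elementary logic}, J. Algebra 89 (1984), 349--374.
\bibitem[Wo]{Wo} J. A. Wolf, \emph{Growth of finitely generated solvable groups
and curvature of Riemannian manifolds}, J. Differential Geom. 2 (1968), 421--446.
\end{thebibliography}
\end{document}
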